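\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\BR}{m^{\mathrm{BR}}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\nn}{\mathsf n}
\newcommand{\hh}{\mathsf h}
\newcommand{\dd}{\mathsf d}

\begin{document}

\title[Polynomial equidistribution in infinite volume]{Polynomial equidistribution of horocycles in hyperbolic $3$-manifolds of infinite volume}
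\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that expanding horocycles in the frame bundle of a convex cocompact hyperbolic $3$-manifold satisfy an asymptotic formula with a power saving, whose main term is the Burger-Roblin measure times a slice of the Patterson-Sullivan measure. For almost every quasi-Fuchsian group, and almost every Schottky group with critical exponent $\delta>1$, the formula holds at every base point. For subgroups of arithmetic lattices with $\delta>3/2$, it holds away from closed geodesic planes of small height. For the generic groups above, it follows that every projection of the Hausdorff measure on the limit set has a H\"older density.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Gamma$ be a torsion-free convex cocompact subgroup of $G=\PSL_2(\C)$, with limit set $\Lambda$ and critical exponent $\delta$. The space $X=\Gamma\backslash G$ is the frame bundle of $M=\Gamma\backslash\mathbb H^3$. Put
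\[
H=\PSL_2(\R),\qquad u_w=\begin{pmatrix}1&0\\ w&1\end{pmatrix},\qquad a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}.
\]
Orbits of $H$ project to geodesic planes in $M$, and orbits of $U=\{u_r:r\in\R\}$ project to horocycles. The goal of this paper is to describe, with a polynomial error term, the distribution of the expanding horocycle $xu_ra_t$ for an \emph{individual} point $x$, when $M$ has infinite volume.

For lattices the limit was found by Ratner \cite{Ra} and Shah \cite{Sh}. A polynomial rate was obtained in the arithmetic case by Lindenstrauss, Mohammadi and Wang \cite{LMW}, following \cite{LM}. In infinite volume, rates are known for the horospherical group $N=\{u_w:w\in\C\}$, where they come from mixing \cite{MO2,TW}. For the smaller group $U$, Mohammadi and Oh \cite{MO1} proved that the Burger-Roblin measure is ergodic when $\delta>1$, which describes almost every orbit. Closures of planes are classified when $M$ is acylindrical \cite{MMO}; see \cite{Mi} for a recent arithmeticity theorem. The closest quantitative result is the isolation theorem for closed $H$-orbits of \cite{MO3}, which is our starting point. We know of no earlier rate of equidistribution for individual $U$-orbits in a convex cocompact manifold of infinite volume.

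We assume throughout that $\delta>1$. Let $g^\pm$ be the endpoints of the geodesic defined by $g\in G$. For $x=\Gamma g$, let $\mu_x$ be the $\delta$-dimensional Hausdorff measure on
\[
\Lambda_x=\{w\in\C:(gu_w)^+\in\Lambda\}.
\]
This is the Patterson-Sullivan measure on $xN$ \cite{Su}. Fix a smooth probability density $\chi_0$ supported in $[-1,1]$, and define the slice of $\mu_x$ along $\R$ at scale $e^{-t}$ by
\[
\sigma_{x,t}(\psi)=e^t\int\psi(r)\chi_0(e^tv)\,d\mu_x(r+iv).
\]
We write $\sigma_x=\lim_{t\to\infty}\sigma_{x,t}$ when the limit exists. Let $\BR$ be the $N$-invariant Burger-Roblin measure, normalized as in Theorem \ref{horo}. Its support is $\{\Gamma g:g^-\in\Lambda\}$.

The group $G$ acts on the space $\R^4$ of Hermitian matrices by $y\mapsto gyg^*$, preserving $Q=-\det$. The stabilizer of $w_0=\left(\begin{smallmatrix}0&i\\-i&0\end{smallmatrix}\right)$ is $H$, so $\cC=\{Q=1\}=Gw_0$ is the space of oriented circles. For $z\in\cC$, let $C_z$ be the corresponding circle, $\Gamma_z$ its stabilizer, and $\delta(z)$ the critical exponent of $\Gamma_z$. Put
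\[
\delta_{\max}=\sup_{z\in\cC}\delta(z),\qquad \cC_\Lambda=\{z\in\cC:C_z\cap\Lambda\ne\emptyset\}.
\]
We will assume one of two Diophantine conditions on $\Gamma$:
\begin{enumerate}
\item[(A)] the elements of $\Gamma$ have algebraic entries;
\item[(B)] for some $D$, we have $|\im\operatorname{tr}\gamma|\gg\|\gamma\|^{-D}$ for all $\gamma\in\Gamma-\{e\}$.
\end{enumerate}

\medskip
\noindent{\bf The case when all planes have small stabilizers.}
Here no base point has to be excluded. Below, $\ell\ge2$ is an integer depending only on $\Gamma$.

\begin{thm}\label{main1}
Suppose that {\rm(B)} holds, or that {\rm(A)} holds and $\delta_{\max}<\delta-1$. Then $\sigma_x$ exists for every $x\in X$. For every compact $\Omega\subset G$ there is $\kappa>0$ such that
\begin{equation}\label{asym}
e^{(2-\delta)t}\int\psi(r)f(xu_ra_t)\,dr=\sigma_x(\psi)\,\BR(f)+O\bigl(e^{-\kappa t}\|\psi\|_{C^1}\|f\|_{C^\ell}\bigr)
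\end{equation}
for all $x\in\Gamma\Omega$, all $t\ge0$, and all smooth $\psi$ and $f$ supported in $[-1,1]$ and $\Gamma\Omega$ respectively.
\end{thm}

Condition (B) holds for almost every quasi-Fuchsian group and almost every Schottky group (Proposition \ref{generic}). Recall that $\delta>1$ for every quasi-Fuchsian group which is not Fuchsian \cite{Bow}.

\begin{cor}\label{cor1}
Let $\Gamma$ be as in Theorem \ref{main1}.
\begin{enumerate}
\item For every $x=\Gamma g$ with $g^-\in\Lambda$, and all $\psi\in C_c^\infty(\R)$ and $f\in C_c^\infty(X)$, there is $\kappa>0$ such that, as $L\to\infty$,
\[
\int\psi(r/L)f(xu_r)\,dr=\BR(f)\int\psi(r/L)\,d\sigma_x(r)+O(L^{\delta-1-\kappa}).
\]
\item If $\Lambda\subset\C$, then every orthogonal projection of the Hausdorff measure $\mathcal H^\delta|_\Lambda$ to a line has a H\"older continuous density.
\item For every $z\in\cC$ we have $\mathcal H^{\delta-1}(C_z\cap\Lambda)<\infty$. This measure is positive if and only if $\Gamma z$ is a dense subset of $\cC_\Lambda$.
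\end{enumerate}
\end{cor}

Known results on all projections or all slices of planar dynamical sets mostly concern dimension \cite{BJ,Shm,Wu,SU}. The analogue of (2) is false for some self-similar measures with dense rotations \cite{Rap}.

\medskip
\noindent{\bf The general case.}
We call $z\in\cC$ \emph{exceptional} if $\delta(z)>\delta-1$. Along an exceptional plane, the left side of \eqref{asym} can grow exponentially. We allow such planes under the following condition:
\begin{enumerate}
\item[(P)] every exceptional $z$ has a closed $\Gamma$-orbit, and $\delta_{\max}<2(\delta-1)$.
\end{enumerate}
Under (A), $\Gamma$ acts on $\R^4$ by matrices over a number field $\mathbb F$. If $\delta(z)>0$, then the fixed space of $\Gamma_z$ is the line $\R z$, which is therefore a point of $\mathbb P^3(\mathbb F)$. We write $\hgt(z)$ for its multiplicative Weil height.

\begin{thm}\label{main2}
Suppose that {\rm(A)} and {\rm(P)} hold. Let $0<\theta<\delta-1$, let $\eta>0$, and let $\Omega\subset G$ be compact. There exist $\kappa>0$ and a finite set $\cE_0$ of exceptional circles such that for all $g\in\Omega$ and $t\ge0$, at least one of the following holds, where $x=\Gamma g$ and $z=gw_0$.
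\begin{enumerate}
\item For all $\psi$ and $f$ as in Theorem \ref{main1},
\[
e^{(2-\delta)t}\int\psi(r)f(xu_ra_t)\,dr=\sigma_{x,t}(\psi)\,\BR(f)+O\bigl(e^{-\kappa t}\|\psi\|_{C^1}\|f\|_{C^\ell}\bigr),
\]
and $|\partial_t\sigma_{x,t}(\psi)|\ll e^{-\kappa t}\|\psi\|_{C^1}$.
\item $\|z-z'\|\le e^{-t/200}$ for some $z'\in\cC$ with $\delta(z')\ge\theta$ and $\hgt(z')\le e^{\eta t}$.
\item $\|z-z'\|\le e^{-\kappa t}$ for some $z'\in\cE_0$.
\end{enumerate}
\end{thm}

Call $z$ \emph{Diophantine} if, for some $D$, we have $\|z-z'\|\gg\hgt(z')^{-D}$ for all $z'$ with $\delta(z')>0$. This holds outside a set of Hausdorff dimension zero. By Liouville's inequality it holds for every algebraic $z$ with $\delta(z)=0$.

\begin{cor}\label{cor2}
Suppose that $\Gamma$ is contained in an arithmetic lattice, conjugated so that {\rm(A)} holds, and that $\delta>3/2$. Then {\rm(P)} holds. If $z=gw_0$ is Diophantine and $x=\Gamma g$, then $\sigma_x$ exists and \eqref{asym} holds, with $\kappa$ and the implied constant depending also on $z$. Moreover, $\sigma_x\ne0$ if and only if $\Gamma z$ is a dense subset of $\cC_\Lambda$.
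\end{cor}

If $M$ is acylindrical, the last condition holds for every Diophantine circle which separates $\Lambda$, by \cite{MMO}.

\begin{rmk}
\begin{enumerate}
\item The factor $2$ in (P), which is the source of the bound $3/2$, reflects a real obstruction. Let $z'$ have a closed orbit, and let $C_z$ be tangent to $C_{z'}$ at $g^+$, a limit point of $\Gamma_{z'}$. For $|r|\le e^{-t/2}$, the frames $xu_ra_t$ stay at bounded distance from the plane of $z'$. So the left side of \eqref{asym} is $\gg e^{(\delta(z')/2-\delta+1)t}$ for suitable $f$ and $\psi$. Most such $z$ are Diophantine. Hence the conclusion of Theorem \ref{main2} fails whenever $\delta(z')>2(\delta-1)$.
\item Cocompact lattices satisfy (P), and for them Theorem \ref{main2} is a form of the main theorem of \cite{LMW}.
\item We do not treat cusps. The exponent $\kappa$ is obtained by contradiction, and we do not compute it.
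\end{enumerate}
\end{rmk}

\medskip
\noindent{\bf Discussion on proofs.}
The outline is that of \cite{BFLM,LMW}: a closing lemma, growth of dimension, and a spectral estimate. The way we use Bourgain's projection theorem follows B\'enard and He \cite{BH}. The new difficulty is that mass is not conserved. Only an exponentially small part of the horocycle stays near the convex core, and its size is not known in advance. An estimate which discards a small part of the horocycle therefore says nothing.

We work instead with the largest possible growth rate $s^*$ of the surviving part, in the spirit of \cite{Fu,Shm}. A failure of the theorem produces a set of surviving trajectories which grows at this rate, and maximality is then used twice. Forwards in time, it makes the next direction of travel nearly independent of the fine position of the plane. Backwards in time, it shows that trajectories cannot merge faster than they branch. If $F(n,b)$ is the entropy of the position of the plane at time $n$ and scale $b$, these two facts give
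\[
F(n+m,b)\ge\tfrac13\bigl(F(n,b-m)+F(n,b)+F(n,b+m)\bigr).
\]
The projection theorem makes this inequality strict at intermediate dimensions, which forces the planes to spread out with dimension close to $3$. On the other hand, a mean square estimate shows that the planes with a large error term form a set of smaller dimension. This gives first $s^*=\delta-1$, and then the power saving. Exceptional planes are removed with a Margulis function, as in \cite{EMM,MO3}.

\medskip
\noindent{\bf Organization.}
In \S\ref{notation} we fix notation and quote two theorems. The closing lemma is proved in \S\ref{closing}, and exceptional planes are treated in \S\ref{isolation}. The growth of dimension is the subject of \S\ref{dimension}, and the mean square estimate that of \S\ref{meansq}. The main theorems are proved in \S\ref{proofs}, and Corollary \ref{cor2} in \S\ref{arith}. The Appendix verifies (B) for generic groups.

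\section{Notation and preliminaries}\label{notation}
From now on
\[
s=\delta-1,\qquad a=a_{\ln2},
\]
and $\log$ is taken in base $2$. Implied constants may depend on $\Gamma$ and on compact sets and radii which have been fixed. In \S\S\ref{closing}--\ref{proofs} we assume either (B), or (A) and (P). Under (B) every $\Gamma_z$ is trivial, so (P) holds in both cases. By \cite{Su}, $\Lambda$ is Ahlfors $\delta$-regular, and $\#\{\gamma\in\Gamma:d(o,\gamma o)\le t\}\ll e^{\delta t}$.

\subsection*{Linear algebra}
Let $o\in\mathbb H^3$ be the point fixed by $\operatorname{PSU}(2)$, and use a $\operatorname{PSU}(2)$-invariant Euclidean norm on $\R^4$ for which $\|g\|=e^{d(o,go)}$. Let $\nn_g$ be the future unit null vector which represents the endpoint of the ray from $o$ through $go$. The Cartan decomposition gives
\begin{equation}\label{cartan}
\|g^{-1}y\|\asymp\|g\|\,|Q(y,\nn_g)|+\|y\bmod\R\nn_g\|+\|g\|^{-1}\|y\|\qquad(y\in\R^4).
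\end{equation}

\begin{lem}\label{linalg}
Let $v\ne0$ be a small vector with $w_0+v\in\cC$. For $q\ge1$ and $\lambda>0$, the set of $r\in[0,1]$ with $\|a^{-q}u_{-r}v\|\le\lambda\|v\|$ is covered by $O(1)$ intervals of length $(2^{-q}\lambda)^{1/2}$.
\end{lem}
\begin{proof}
The component of $v$ along $w_0$ is $O(\|v\|^2)$, and the vectors $u_r\nn_a$ span $w_0^\perp$. So $p(r)=Q(v,u_r\nn_a)/\|v\|$ is a polynomial of degree at most $2$ whose largest coefficient is $\asymp1$. By \eqref{cartan}, $|p(r)|\ll2^{-q}\lambda$ on the set in question.
\end{proof}

\subsection*{Branches}
For a compact set $\Omega\subset G$, $g\in\Omega$ and $T\in\mathbb N$, the set of \emph{branches} is
\[
\cB_\Omega(g,T)=\{r\in2^{-T}\mathbb Z\cap[0,1):gu_ra^T\in\Gamma\Omega\}.
\]
The distance to the convex hull of $\Lambda$ is convex along geodesics, and the convex core is compact. Hence there is a compact set $\Omega'$ such that, for every branch $r$ and $0\le n\le T$, we can choose $\gamma_n=\gamma_n(r)\in\Gamma$ with $\gamma_n^{-1}gu_ra^n\in\Omega'$ and $\gamma_0=e$. The \emph{position of the plane at time $n$} is
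\[
Z_n=Z_n(r)=\gamma_n^{-1}gw_0\in\Omega'w_0.
\]
For $z\in\cC$ with $\|z\|\le R$, put
\[
\Gamma_R(z,n)=\{\gamma\in\Gamma:R^{-1}2^n\le\|\gamma\|\le R2^n,\ \|\gamma^{-1}z\|\le R\}.
\]
These are the orbit points at distance about $n\ln2$ from $o$ which lie near the plane of $z$. We use the following elementary facts without further comment.
\begin{itemize}
\item If $R$ is large in terms of $\Omega$, then $\gamma_n^{-1}\gamma_{n+m}$ lies in $\Gamma_R(Z_n,m)$, and its inverse lies in $\Gamma_R(Z_{n+m},m)$.
\item The element $\gamma_n$ determines $r$ up to $O(2^{-n})$. Conversely, knowing $r$ up to $O(2^{-n})$ leaves $O(1)$ choices for $\gamma_n$.
\item For each $R$ there is $\Omega$ with $\#\Gamma_R(z,n)\ll\max\{\#\cB_\Omega(g,n):g\in\Omega,\ gw_0=z\}$. Indeed, boundedly many expanding horocyclic arcs come within bounded distance of every point of a circle of radius $n\ln 2$ in the plane.
\item If $\|z-z'\|\ll2^{-n}$, then $\Gamma_R(z,n)\subset\Gamma_{R'}(z',n)$ for some $R'\ll R$.
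\end{itemize}

\begin{lem}\label{rich}
For $c>0$, the set of $z\in\cC$ with $\|z\|\le R$ and $\#\Gamma_R(z,k)\ge2^{(s+c)k}$ is covered by $O(2^{(3-c)k})$ balls of radius $2^{-k}$.
\end{lem}
\begin{proof}
By \eqref{cartan}, a given $\gamma$ belongs to $\Gamma_{2R}(z,k)$ only if $|Q(z,\nn_\gamma)|\ll2^{-k}$. This confines $z$ to a subset of $\cC\cap B(0,2R)$ of volume $O(2^{-k})$. So the integral of $\#\Gamma_{2R}(z,k)$ over $\cC\cap B(0,2R)$ is $O(2^{sk})$. The integrand is at least $2^{(s+c)k}$ on the $2^{-k}$-neighborhood of our set.
\end{proof}

\subsection*{Two quoted theorems}
The first is the equidistribution of expanding horospheres. It follows by thickening from the decay of matrix coefficients; the spectral gap needed for this holds in dimension $3$ when $\delta>1$.

\begin{thm}[{Mohammadi-Oh \cite[\S5]{MO2}}]\label{horo}
There are $\kappa_0>0$, $\ell\geq 2$ and a normalization of $\BR$ such that, for $t\ge0$,
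\[
e^{(2-\delta)t}\int_\C\Psi(w)f(xu_wa_t)\,dw=\mu_x(\Psi)\,\BR(f)+O\bigl(e^{-\kappa_0t}\|\Psi\|_{C^\ell}\|f\|_{C^\ell}\bigr),
\]
uniformly when $x$ and the supports of $\Psi$ and $f$ lie in fixed compact sets.
\end{thm}

In the second, $N_\rho$ denotes the covering number at scale $\rho$.

\begin{thm}[{Bourgain \cite{Bo}; He \cite[Thm.~1]{He}}]\label{proj}
Given $0<d<3$ and $\zeta>0$, there is $\e_1>0$ such that the following holds for small $\rho$. Let $A$ be a subset of the unit ball of $\R^3$, and let $\lambda$ be a probability measure on lines through the origin. Suppose that $N_\rho(A)\ge\rho^{-d+\e_1}$, and that for all $\varrho\ge\rho$, all points $y$ and all $2$-dimensional subspaces $P$,
\[
N_\rho(A\cap B(y,\varrho))\le\rho^{-\e_1}\varrho^\zeta N_\rho(A),\qquad\lambda\{L:\angle(L,P)\le\varrho\}\le\rho^{-\e_1}\varrho^\zeta.
\]
Then for all $L$ outside a set of $\lambda$-measure at most $\rho^{\e_1}$, and all $A'\subset A$ with $N_\rho(A')\ge\rho^{\e_1}N_\rho(A)$, the orthogonal projection of $A'$ to $L$ has covering number at least $\rho^{-d/3-\e_1}$.
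\end{thm}

\section{Closing lemma}\label{closing}
In this section we show that if many branches arrive at almost the same plane, then we started near a plane with a large stabilizer. We need an orbit count which is uniform over subgroups.

\begin{lem}\label{orbit}
For $\theta>0$ there is $C_\theta\ge1$ such that every subgroup $\Delta<\Gamma$ with critical exponent less than $\theta$ satisfies
\[
\#\{\gamma\in\Delta:d(p,\gamma q)\le t\}\le C_\theta e^{\theta t}\qquad(p,q\in\Gamma o,\ t\ge0).
\]
\end{lem}
\begin{proof}
Let $B(p,q,t)$ be the set being counted. Fix $t_0$, and let $A$ be the supremum of $e^{-\theta t}\#B(p,q,t)$ over $p,q\in\Gamma o$ and $t\le t_0$. Choose $B=B(p,q,t)$ with $\#B\ge Ae^{\theta t}/2$. Let $j$ be a large constant depending on $\theta$. Suppose that $A$ is large in terms of $j$; then so is $t$.

The proportion of $\gamma\in B$ with $d(p,\gamma q)\le t-j$ is at most $2e^{-\theta j}$. For any point $y$, the proportion whose Gromov product $(\gamma q|y)_p$ exceeds $j$ is $O(e^{-\theta j})$. Indeed, by quasiconvexity of $\Gamma o$, these elements lie in $B(p',q,t-j+O(1))$ for a single $p'\in\Gamma o$. The same holds for $(\gamma^{-1}p|y)_q$.

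We can therefore choose $\gamma_1,\dots,\gamma_{2k}\in B$ successively, with at least $\#B/2$ choices each time, so that the broken geodesic
\[
p,\quad\gamma_1q,\quad\gamma_1\gamma_2^{-1}p,\quad\gamma_1\gamma_2^{-1}\gamma_3q,\quad\dots
\]
has sides of length in $[t-j,t]$ and Gromov products at most $j$ at its vertices. Each vertex then lies within $O(j)$ of the geodesic from the previous vertex to the last one. So the last vertex determines the sequence up to $K^{2k}$ choices, where $K$ depends only on $j$. If $A\ge4K$, we obtain at least $e^{2k\theta t}$ points of $\Delta p$ within distance $2kt$ of $p$, for all $k$. This contradicts the hypothesis, so $A$ is bounded independently of $t_0$ and $\Delta$.
\end{proof}

\begin{Def}
A circle $z$ is \emph{$(\theta,\tau,T)$-spread} if, for every $n\le\tau T$, each ball of radius $2^{-T/100}$ contains $\gamma^{-1}z$ for at most $C_\theta2^{\theta n}$ elements $\gamma\in\Gamma$ with $\|\gamma\|\le2^n$.
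\end{Def}

\begin{lem}[Closing lemma]\label{close}
Let $0<\theta<s$ and $\eta>0$. There is $0<\tau\le1/100$ such that the following hold for every $R$ and all $z\in\cC$ with $\|z\|\le R$.
\begin{enumerate}
\item Let $T$ be large in terms of $R$. Under {\rm(B)}, $z$ is $(\theta,\tau,T)$-spread. Under {\rm(A)}, either $z$ is $(\theta,\tau,T)$-spread, or $\|z-z'\|\le2^{-T/150}$ for some $z'\in\cC$ with $\delta(z')\ge\theta$ and $\hgt(z')\le2^{\eta T}$.
\item If $\delta(z)=0$, then $z$ is $(\theta,\tau,T)$-spread for arbitrarily large $T$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $z$ is not spread, and let $B\subset\Gamma$ be a set witnessing this. Every $\gamma\in BB^{-1}$ satisfies $\|\gamma\|\le2^{2\tau T}$ and $\|\gamma z-z\|\ll2^{(\tau-1/100)T}$.

Under (B), take such a $\gamma\ne e$. There is $g_0\in G$ within $O(2^{(\tau-1/100)T})$ of the identity such that $g_0\gamma$ fixes $z$, and so has real trace. This contradicts (B) if $\tau$ is small.

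Under (A), these elements have word length $O(\tau T)$, by convex cocompactness. So their entries have denominators and Galois conjugates of size $2^{O(\tau T)}$. Consider the linear system $(\gamma-1)y=0$, $\gamma\in BB^{-1}$. By Liouville's inequality, a nonzero minor of maximal order is at least $2^{-O(\tau T)}$ in absolute value. Cramer's rule gives a solution within $2^{O(\tau T)-T/100}$ of $z$, which we rescale to a point $z'\in\cC$. The set $B$ lies in one coset $\Gamma_{z'}\gamma_0$. More precisely it lies in $\Delta\gamma_0$, where $\Delta<\Gamma_{z'}$ is generated by $BB^{-1}$. By Lemma \ref{orbit}, $\Delta$ has critical exponent at least $\theta$. In particular it is non-elementary, so the solution space is a line. This line is spanned by a vector of $3\times3$ minors, whence $\hgt(z')\le2^{O(\tau T)}$. This proves (1).

For (2) we may assume (A), and that $\eta$ is small. If $z$ is not spread for any large $T$, then (1) gives circles $z'_T\to z$. By Liouville's inequality $z'_T=z'_{T+1}$ for large $T$. Hence $z=z'_T$, and $\delta(z)>0$.
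\end{proof}

\section{Isolation of exceptional planes}\label{isolation}
In this section we bound the number of branches, and show that branches of maximal growth stay away from exceptional planes. Let $\cE$ be the set of exceptional circles; it is countable. Put
\[
s^*=\max\bigl\{s,\ \sup\{\dim_H(C_z\cap\Lambda):\delta(z)=0\}\bigr\}.
\]
We will prove in Lemma \ref{sstar} that $s^*=s$.

\begin{Def}
A sequence $(g_i,T_i)$, with $g_i$ in a compact set $\Omega$ and $T_i\to\infty$, is \emph{admissible} if $\|g_iw_0-z'\|\ge2^{-o(T_i)}$ for each fixed $z'\in\cE$.
\end{Def}

\begin{prop}\label{iso}
Let $(g_i,T_i)$ be admissible, and let $W_i\subset\cB_\Omega(g_i,T_i)$.
\begin{enumerate}
\item We have $\log\#W_i\le s^*T_i+o(T_i)$.
\item Suppose that equality holds. Then for all $z'\in\cE$ and $\e>0$, the proportion of $r\in W_i$ with $\min_{n\le T_i}\|Z_n(r)-z'\|\le2^{-\e T_i}$ tends to $0$.
\end{enumerate}
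\end{prop}

The reason is that an excursion towards a closed plane carries at most half of the entropy of that plane. The corresponding fact for a cusp appears in \cite{ELMV}.

\begin{proof}
We drop the index $i$. Let $r$ be uniformly distributed on $W$, with binary digits $\omega_1,\omega_2,\dots$, and put $\omega_k=0$ for $k\le0$. Let $x_k=\Gamma gu_{r_k}a^k$, where $r_k$ is the truncation of $r$ to $k$ digits. Then $x_{k+1}=x_ku_{\omega_{k+1}/2}\,a$, and the $x_k$ with $k\le T$ lie in a fixed compact set $\mathcal K\subset X$.

\smallskip\noindent{\bf Step 1: a limit measure.}
Choose $k$ uniformly in $[0,T)$. Along a subsequence, the law of $(x_k,(\omega_{k+j})_j)$ converges to a probability measure $\nu$ on $X\times\{0,1\}^{\mathbb Z}$. It is invariant under the homeomorphism $\Theta(x,\omega)=(xu_{\omega_1/2}\,a,\ \text{shift of }\omega)$. Let $\mathcal P$ be the $\sigma$-algebra generated by $x$ and $(\omega_j)_{j\le0}$, and let $\iota=-\log\nu(\omega_1\mid\mathcal P)$. Then
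\[
-\log\nu(\omega_1,\dots,\omega_q\mid\mathcal P)=\sum_{k<q}\iota\circ\Theta^k.
\]
So the Birkhoff average $\bar\iota$ of $\iota$ is the dyadic local dimension of the conditional law of $r'=\sum_{j\ge1}\omega_j2^{-j}$ given $\mathcal P$. It is almost surely at most the Hausdorff dimension of any set carrying this law.

Write $x=\Gamma g'$ and $z=g'w_0$. Almost surely $(g'u_{r'})^+\in C_z\cap\Lambda$, because the forward orbit is bounded. Hence $\bar\iota\le s^*$ where $\delta(z)=0$. There are countably many $H$-orbits with $\delta(z)>0$. On each of them, Poincar\'e recurrence shows that $(g'u_{r'})^+$ is almost surely a conical limit point of $\Gamma_z$, so that $\bar\iota\le\delta(z)$. Thus, if $X_\cE=\{\Gamma g':g'w_0\in\cE\}$,
\begin{equation}\label{iota}
\bar\iota\le1\ \text{ a.e.,}\qquad\bar\iota\le s^*\ \text{ a.e. outside }X_\cE.
\end{equation}

\smallskip\noindent{\bf Step 2: a Margulis function.}
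Fix $\delta_{\max}/2<\beta<\beta'<s$, which is possible by (P). Let $\cE'\subset\cE$ be a finite union of $\Gamma$-orbits. It is closed and discrete. Put
\[
\dd(\Gamma g')=\min_{z'\in\cE'}\|g'^{-1}z'-w_0\|,\qquad Y=\{\dd=0\}.
\]
We claim that if $q$ is large, and $x\in\mathcal K-Y$ has $\dd(x)$ small in terms of $q$, then
\begin{equation}\label{margulis}
\sum_{x'}\dd(x')^{-\beta}\le2^{\beta'q}\,\dd(x)^{-\beta}.
\end{equation}
Here the sum is over the words of $q$ digits along which $x$ stays in $\mathcal K$, and $x'=xu_{r'}a^q$ is the endpoint of the word.

By discreteness, one circle $z'$ realizes the minimum along all these words. So $\dd(x')=\|a^{-q}u_{-r'}v\|$ with $\|v\|=\dd(x)$. For $z'\in\cE'$ the set $\Gamma_R(z',n)$ lies in finitely many cosets of $\Gamma_{z'}$, so it has $O(2^{2\beta n})$ elements. As the words stay within $2^{-q}$ of $Y$, an interval of length $2^{-j}$ contains $O(2^{2\beta(q-j)})$ of the $r'$, for $0\le j\le q$. By Lemma \ref{linalg}, the terms with $\dd(x')\asymp2^{q-2j}\dd(x)$ contribute $O(2^{\beta q}\dd(x)^{-\beta})$. The constants do not depend on $q$, and summing over $0\le j\le q$ proves \eqref{margulis}.

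\smallskip\noindent{\bf Step 3: counting entropy.}
Let $h_k$ be the entropy of the conditional law of $(\omega_{k+1},\dots,\omega_{k+q})$ given the values of $\omega_1,\dots,\omega_k$. Then $\sum_{k\le T-q}\mathbb Eh_k\ge q\log\#W-2q^2$. Let $L$ bound the factor by which $\dd$ changes in $q$ steps. For small $\lambda>0$ put
\[
D=\log^+(\lambda/\dd),\qquad e_k=\mathbb E\bigl(D(x_{k+q})-D(x_k)\mid\omega_1,\dots,\omega_k\bigr).
\]
By admissibility, $\sum_{k\le T-q}\mathbb Ee_k\ge-o(T)$. There are three cases.
\begin{itemize}
\item If $\dd(x_k)\le\lambda/L$, then $h_k+\beta e_k\le\beta'q$, by \eqref{margulis} and Jensen's inequality.
\item If $\lambda/L<\dd(x_k)\le L\lambda$, then $h_k+\beta e_k\le q+\log L$. The $\nu$-measure of the closure of this region tends to $0$ with $\lambda$.
\item If $\dd(x_k)>L\lambda$, then $e_k=0$.
\end{itemize}
Choose $\lambda$ with $\nu(\dd=L\lambda)=0$. In the third region, the average of $h_k$ can only increase if we condition just on finitely many past digits and on a finite partition of $X$ with $\nu$-null boundaries. Passing to the limit and then refining, we see that this region contributes at most $q\int_{X-Y}\bar\iota\,d\nu$ to the limit of $\frac1T\sum\mathbb Eh_k$. Letting $\lambda\to0$, we get
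\[
\limsup\tfrac1T\log\#W\le\int_{X-Y}\bar\iota\,d\nu+\beta'\nu(Y).
\]
Now let $\cE'$ increase to $\cE$. By \eqref{iota}, the upper limit is at most $s^*-(s^*-\beta')\nu(X_\cE)$. This proves (1).

In the case of equality, every limit $\nu$ gives measure zero to $Y$. A branch with $\dd(x_n)\ll2^{-\e T}$ for one $n$ has $\dd(x_k)\le2^{-\e T/2}$ for $\gg\e T$ values of $k$. So the proportion of such branches tends to $0$, which proves (2).
\end{proof}

\section{Growth of transversal dimension}\label{dimension}
This section is devoted to the following proposition, which is the main step of the paper. We omit integer parts from the notation.

\begin{prop}\label{full}
Let $0<\theta<s$, $0<\tau\le1/100$ and $\e_0>0$. There is $b_0>0$ with the following property. Let $(g_i,T_i)$ be admissible, let $g_iw_0$ be $(\theta,\tau,T_i)$-spread, and let $W_i\subset\cB_\Omega(g_i,T_i)$ satisfy $\log\#W_i\ge s^*T_i-o(T_i)$. Then for $1/2\le n\le1$, $0<b\le b_0$ and all large $i$, the set $Z_{nT_i}(W_i)$ cannot be covered by $2^{(3-\e_0)bT_i}$ balls of radius $2^{-bT_i}$.
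\end{prop}

We drop the index $i$. In proving the proposition we may pass to subsequences, and to subsets of $W$ of relative size $2^{-o(T)}$.

\subsection*{The entropy profile}
By Proposition \ref{iso}(2) and a diagonal argument, we may assume that $\|Z_j(r)-z'\|\ge2^{-o(T)}$ for each $z'\in\cE$, uniformly in $r\in W$ and $j\le T$. Proposition \ref{iso}(1) then gives, for every $R$,
\begin{equation}\label{count}
\#\Gamma_R(Z_j(r),l)\le2^{s^*l+o(T)}\qquad(r\in W,\ 0\le j,l\le T).
\end{equation}
Let $r$ be uniformly distributed on $W$. By \eqref{count}, $\gamma_j$ takes at most $2^{s^*j+o(T)}$ values, and each value is taken by at most $2^{s^*(T-j)+o(T)}$ branches. Hence
\begin{equation}\label{atoms}
\text{every value of $\gamma_j$ has probability at most }2^{-s^*j+o(T)}.
\end{equation}

For random variables $\xi,\xi'$ on $W$, let $J(\xi|\xi')=-\frac1T\log\mathbb P(\xi|\xi')$ be the normalized information function, and let $\hh(\xi|\xi')=\mathbb EJ(\xi|\xi')$. If $\xi$ takes at most $2^{cT}$ values for each value of $\xi'$, then
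\begin{equation}\label{tail}
\mathbb P\bigl(J(\xi|\xi')>c+\lambda\bigr)\le2^{-\lambda T}\qquad(\lambda>0).
\end{equation}
For $n,b\in[0,1]$, let $Z[n,b]$ be the dyadic cube of side $2^{-bT}$ in $\R^4$ which contains $Z_{nT}$. We may assume that there is a function $F$ on $[0,1]^2$ with
\begin{equation}\label{profile}
J(Z[n,b])\to F(n,b)\quad\text{in probability and in mean.}
\end{equation}
To see this, fix finitely many pairs $(n,b)$ and $\lambda>0$. Partition $W$ according to the values of the functions $J(Z[n,b])$, rounded to multiples of $\lambda$, and keep the largest class. Its relative size is bounded below. After conditioning on it, the probability of a cube grows by at most a bounded factor, and it drops by more than a factor $2^{\lambda T}$ only on an event of probability $O(2^{-\lambda T})$. A diagonal argument gives \eqref{profile} for rational pairs. Given $Z[n,b]$, the cube $Z[n',b']$ takes $O(2^{C_0(|n-n'|+|b-b'|)T})$ values, with $C_0$ absolute. By \eqref{tail}, $F$ is $C_0$-Lipschitz in each variable, and \eqref{profile} extends to all pairs.

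The function $F$ is nondecreasing in $b$, and $F(n,0)=0$. Since $gw_0$ is spread, \eqref{atoms} gives
\begin{equation}\label{start}
F(\tau/2,1/100)\ge c_1:=(s-\theta)\tau/2.
\end{equation}

\begin{lem}[Main inequality]\label{heat}
Let $0<m\le b/2$, $n+m\le1$ and $b+m\le1$.
\begin{enumerate}
\item $F(n+m,b)\ge\frac13\bigl(F(n,b-m)+F(n,b)+F(n,b+m)\bigr)$.
\item For $0<d<3$ there is $\e>0$, depending only on $d$ and $s$, such that if
\[
|F(n,b+j)-F(n,b)-dj|\le\e m\quad\text{for all }0\le j\le m,
\]
then $\e m$ can be added to the right side of {\rm(1)}.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\gamma=\gamma_{nT}^{-1}\gamma_{(n+m)T}$ and $\rho=2^{-mT}$, so that $Z_{(n+m)T}=\gamma^{-1}Z_{nT}$ and $\|\gamma\|\asymp\rho^{-1}$.

\smallskip\noindent{\bf Step 1: consequences of maximality.}
Let $c\ge m$. By \eqref{count}, $\gamma$ takes at most $\rho^{-s^*-o(1)}$ values given $Z[n,c]$. Applying \eqref{count} to $\gamma^{-1}$, we get the same bound given $Z[n+m,c]$. On the other hand, $Z_{nT}$ is a function of $\gamma_{nT}$, so \eqref{count} and \eqref{atoms} give
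\[
\hh(\gamma|Z[n,c])\ge\hh(\gamma_{(n+m)T})-\hh(\gamma_{nT})\ge s^*m-o(1).
\]
Together with \eqref{tail}, this shows that
\begin{equation}\label{forward}
\begin{gathered}
J(\gamma|Z[n,c])\to s^*m\quad\text{in probability and in mean,}\\
\hh(\gamma|Z[n+m,c])\le s^*m+o(1).
\end{gathered}
\end{equation}
Moreover, for each value of $Z[n,c]$ and each ball $B$ of radius $\varrho\in[\rho,1]$,
\begin{equation}\label{frostman}
\#\{\text{possible values of $\gamma$ with }\nn_\gamma\in B\}\le(\varrho/\rho)^{s^*}2^{o(T)}.
\end{equation}
Indeed, write $\varrho=2^{-j}$. The condition $\nn_\gamma\in B$ leaves $O(1)$ choices for $\gamma_{nT}^{-1}\gamma_{nT+j}$. For each choice, the circles $Z_{nT+j}$ lie within $O(2^{j-mT})$ of one another, and \eqref{count} applies with $l=mT-j$.

\smallskip\noindent{\bf Step 2: reduction to projections.}
Let $P$ be the image of $Z_{nT}$ in $\R^4/\R\nn_\gamma$, rounded at scale $2^{-bT}$. Let $\pi$ be the number $Q(Z_{nT},\nn_\gamma)$, rounded at scale $2^{-(b+m)T}$. By \eqref{cartan}, the pair $(Z[n+m,b],\gamma)$ determines $Z[n,b-m]$, $P$ and $\pi$ up to $O(1)$ choices. Also $(Z[n,b],\gamma)$ determines $Z[n,b-m]$ and $P$ up to $O(1)$ choices. By the chain rule, $\hh(Z[n+m,b],\gamma)$ is at least
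\[
\hh(Z[n,b-m])+\hh(\gamma|Z[n,b-m])+\hh(P|Z[n,b-m],\gamma)+\hh(\pi|Z[n,b],\gamma)-o(1).
\]
By \eqref{forward} the entropies of $\gamma$ on the two sides cancel, and we obtain
\begin{equation}\label{chain}
F(n+m,b)\ge F(n,b-m)+\hh(P|Z[n,b-m],\gamma)+\hh(\pi|Z[n,b],\gamma)-o(1).
\end{equation}

Let $c\in\{b-m,b\}$. Fix a value of $Z[n,c]$ and a circle $z_0$ in this cube. Since $c\ge m$, we can write
\[
Z_{nT}=z_0+2^{-cT}(\xi+O(\rho)),
\]
where $\xi$ is a bounded vector in the tangent space $z_0^\perp$ which depends only on $Z[n,c+m]$. By \eqref{cartan}, $|Q(z_0,\nn_\gamma)|\ll\rho$. So $\nn_\gamma$ is within $O(\rho)$ of a point $\nn'_\gamma$ on the circle of future unit null vectors of $z_0^\perp$. Up to $O(1)$ choices, $P$ (for $c=b-m$) is $\xi\bmod\R\nn'_\gamma$ at scale $\rho$, and $\pi$ (for $c=b$) is $Q(\xi,\nn'_\gamma)$ at scale $\rho$. We identify $z_0^\perp$ with $w_0^\perp\simeq\R^3$ by a bounded element of $G$.

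\smallskip\noindent{\bf Step 3: proof of (1).}
Take three copies of $\gamma$ which are conditionally independent given $Z[n,c+m]$. By \eqref{forward}, the triple has entropy at most $3s^*m+o(1)$ given $Z[n,c]$, and entropy $3s^*m+o(1)$ given $Z[n,c+m]$. Hence the entropy of $Z[n,c+m]$, given $Z[n,c]$ and the triple, is $F(n,c+m)-F(n,c)+o(1)$.

By \eqref{forward} and \eqref{frostman}, with probability $1-o(1)$ the three vectors $\nn'_\gamma$ are $2^{-o(T)}$-separated. They then form a basis of $\R^3$ with determinant at least $2^{-o(T)}$. Apply subadditivity of entropy to the three numbers $Q(\xi,\nn'_\gamma)$, and Shearer's inequality to the three pairs of coordinates of $\xi$ in this basis. Dropping the conditioning on two of the copies, we get
\begin{align*}
\hh(\pi|Z[n,b],\gamma)&\ge\tfrac13\bigl(F(n,b+m)-F(n,b)\bigr)-o(1),\\
\hh(P|Z[n,b-m],\gamma)&\ge\tfrac23\bigl(F(n,b)-F(n,b-m)\bigr)-o(1).
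\end{align*}
Now (1) follows from \eqref{chain}.

\smallskip\noindent{\bf Step 4: proof of (2).}
Let $\e_1$ be given by Theorem \ref{proj} with $\zeta=\min(d,s/2)$, and put $\e=\e_1/10$. It is enough to show that the event
\begin{equation}\label{event}
J(\pi|Z[n,b],\gamma)\le(d/3+\e_1/2)m
\end{equation}
has probability $o(1)$, since this improves the first inequality of Step 3 by more than $\e m$.

Suppose not. By \eqref{profile}, monotonicity in $j$, and \eqref{forward}, with probability $1-o(1)$ we have
\[
\sup_{0\le j\le m}\bigl|J(Z[n,b+j]\,|\,Z[n,b])-dj\bigr|\le\e m+o(1),\qquad J(\gamma|Z[n,b+m])\ge s^*m-o(1).
\]
Choose a value of $Z[n,b]$ given which these bounds and \eqref{event} hold together with probability bounded below. Let $\mathcal G$ be the set of pairs $(Z[n,b+m],\gamma)$ which then occur, and let $A$ and $\mathcal D$ be its two coordinate projections. We view $A$ as a set of vectors $\xi\in\R^3$, of bounded multiplicity at scale $\rho$. The bounds above give
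\[
\#A\le\rho^{-d-\e-o(1)},\qquad\#\mathcal D\le\rho^{-s^*-o(1)},\qquad\#\mathcal G\ge\rho^{-d-s^*+\e+o(1)}.
\]
Hence $\#A\ge\rho^{-d+\e+o(1)}$ and $\#\mathcal D\ge\rho^{-s^*+2\e+o(1)}$. They also show that a ball of radius $\varrho\ge\rho$ contains at most $\rho^{-3\e-o(1)}\varrho^d\#A$ points of $A$.

The $\varrho$-neighborhood of a plane meets the circle of null vectors in $O(1)$ arcs of length $O(\varrho^{1/2})$. By \eqref{frostman}, it contains $\nn'_\gamma$ for a proportion at most $\rho^{-2\e-o(1)}\varrho^{s/2}$ of the $\gamma\in\mathcal D$. So Theorem \ref{proj} applies to $A$, after a bounded rescaling, and to the functionals $Q(\cdot,\nn'_\gamma)$ with the uniform measure on $\mathcal D$. For a proportion at least $\rho^{3\e}$ of the $\gamma\in\mathcal D$, the fiber of $\mathcal G$ over $\gamma$ has at least $\rho^{3\e}\#A$ elements. Thus for some $\gamma$ the variable $\pi$ takes $\gg\rho^{-d/3-\e_1}$ values on the event \eqref{event}. But by the definition of that event it takes at most $\rho^{-d/3-\e_1/2}$ values there.
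\end{proof}

\subsection*{Solving the inequality}
If $Z_{nT}(W)$ is covered by $2^{(3-\e_0)bT}$ balls of radius $2^{-bT}$, then $F(n,b)\le(3-\e_0)b$. So Proposition \ref{full} follows from the next lemma.

\begin{lem}
Given $c_1,\e_0>0$, there is $b_0>0$ with the following property. Let $F$ be $C_0$-Lipschitz in each variable on $[0,1]^2$ and nondecreasing in $b$, with $F(n,0)=0$. Suppose that $F$ satisfies both conclusions of Lemma \ref{heat}, and that $F(n_1,1/100)\ge c_1$ for some $n_1\le1/100$. Then $F(n,b)>(3-\e_0)b$ for $n\ge1/2$ and $0<b\le b_0$.
\end{lem}
\begin{proof}
Letting $m\to0$ in Lemma \ref{heat}(1), we find $\partial_nF\ge0$ wherever $F$ is differentiable. So $F$ is nondecreasing in $n$.

We first prove a linear lower bound. The function $\Phi(n,b)=b^2+\frac13b(n-\frac15)$ satisfies Lemma \ref{heat}(1) with equality when $m=b/2$. Consider $F-c_1\Phi$ on $[\frac1{100},\frac12]\times[0,\frac3{200}]$. It is nonnegative where $b=0$, where $b\ge1/100$, and where $n\le1/10$. If its minimum were negative, take a minimizing point $(n,b)$ with $n$ least. Lemma \ref{heat}(1) shows that the minimum is also attained at time $n-b/2$, a contradiction. Hence
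\begin{equation}\label{linear}
F(n,b)\ge c_1b/60\qquad(n\ge1/4,\ b\le1/100).
\end{equation}

If the lemma fails, there are such functions $F_j$ and numbers $b_j\to0$ with $F_j(1/2,b_j)\le(3-\e_0)b_j$. Put $L_j=b_j^{-1/4}$. The function $n\mapsto\int_0^{L_jb_j}F_j(n,b)\,db$ is nondecreasing and is $O(L_j^2b_j^2)$. So on some interval $[n_j,n_j+L_jb_j]\subset[1/4,1/2]$ it increases by only $O(L_j^3b_j^3)=o(b_j^2)$. Therefore a subsequence of the functions $b_j^{-1}F_j(n_j+b_jn,b_jb)$ converges locally uniformly on $[0,\infty)^2$ to a function $F_\infty(b)$ which does not depend on $n$.

By Lemma \ref{heat}(1), $F_\infty$ is concave. Also $F_\infty(0)=0$ and $F_\infty(1)\le3-\e_0$, and $F_\infty(b)\ge c_1b/60$ by \eqref{linear}. So at a point of differentiability $b>1$, the derivative $d$ lies in $(0,3)$. For any small fixed $m$, the rescaled $F_j$ satisfy the hypothesis of Lemma \ref{heat}(2) when $j$ is large. In the limit we get $F_\infty(b)\ge F_\infty(b)+\e m-o(m)$ as $m\to0$, which is absurd.
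\end{proof}

\section{A mean square estimate}\label{meansq}
In this section we show that the planes with a large error term form a set of dimension less than $3$. The use of energy integrals in this problem goes back to \cite{MO1}.

Fix a compact set $\Omega\subset G$. A \emph{test pair} $(f,\chi)$ consists of smooth functions supported in $\Gamma\Omega$ and $[-1,1]$ respectively, with $C^\ell$-norms at most $1$ and $\int\chi=\BR(f)$. Its error term is
\[
E_k(x,\psi)=2^{(1-s)k}\int\psi(r)f(xu_ra^k)\,dr-2^k\int\psi(r)\chi(2^kv)\,d\mu_x(r+iv).
\]
Fix a smooth $\psi_0\ge0$, supported in $[-1,1]$, whose integer translates sum to $1$. A change of variables gives
\begin{equation}\label{scaling}
E_{n+k}\bigl(x,\psi_0(2^n\cdot-j)\bigr)=2^{-sn}E_k(xu_{j2^{-n}}a^n,\psi_0).
\end{equation}
For bounded $g$ and $x=\Gamma g$, an interval of $r$ of length $2^{-k}$ contributes $O(2^{-sk})$ to either term of $E_k$. It contributes nothing unless $gu_ra^k\in\Gamma\Omega_1$ on it, where $\Omega_1$ is a fixed compact set. We call this the \emph{trivial bound}.

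\begin{lem}\label{L2}
There is $0<\kappa_1<1$ such that, for every compact $\Omega'\subset G$ and every test pair,
\[
\int_{\Omega'}|E_k(\Gamma g,\psi_0)|^2\,dg\ll2^{-\kappa_1k}.
\]
\end{lem}
\begin{proof}
Let $\mathsf r_\alpha$ be the diagonal element with $\mathsf r_\alpha u_w\mathsf r_\alpha^{-1}=u_{e^{i\alpha}w}$. By invariance of Haar measure, it is enough to bound the mean square of $E_k(x\mathsf r_\alpha u_{iv},\psi_0)$ over $\alpha$ and $|v|\le1$, uniformly for $x$ in a compact set.

Let $\Psi(r+iv)=\psi_0(r)\psi_1(v)$, where $\psi_1\in C_c^\infty(\R)$ equals $1$ on $[-3,3]$. Let $\lambda_1$ be $2^{(2-\delta)k}$ times Lebesgue measure on a suitable $O(2^{-k})$-neighborhood of $\Lambda_x$, and let $\lambda_2=\mu_x$; restrict both to a large disc. By Ahlfors regularity, both give mass $O(\varrho^\delta)$ to every disc of radius $\varrho$. Put
\[
\varphi_1(\alpha,w)=\Psi(e^{-i\alpha}w)f(xu_wa^k\mathsf r_\alpha),\qquad\varphi_2(\alpha,w)=\Psi(e^{-i\alpha}w),
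\]
and let $P_{j,\alpha}$ be the image of $\varphi_j(\alpha,\cdot)\lambda_j$ under $w\mapsto\im(e^{-i\alpha}w)$. As a function of $v\in[-1,1]$, $E_k(x\mathsf r_\alpha u_{iv},\psi_0)$ equals
\[
P_\alpha:=P_{1,\alpha}-P_{2,\alpha}*2^k\chi(-2^k\,\cdot).
\]

Expand $\varphi_j=\sum_l\varphi_{jl}(w)e^{il\alpha}$. The $\varphi_j$ are uniformly $C^2$ in $\alpha$, so $\sum_l\|\varphi_{jl}\|_\infty\ll1$. In polar coordinates, the Fourier formula for the $(1+s/2)$-energy gives
\[
\iint|\widehat{\varphi_{jl}\lambda_j}(\xi ie^{i\alpha})|^2|\xi|^{s/2}\,d\xi\,d\alpha\ll\|\varphi_{jl}\|_\infty^2\iint\frac{d\lambda_j(w)\,d\lambda_j(w')}{|w-w'|^{1+s/2}}\ll\|\varphi_{jl}\|_\infty^2.
\]
By Minkowski's inequality,
\begin{equation}\label{sobolev}
\iint|\widehat{P_{j,\alpha}}(\xi)|^2|\xi|^{s/2}\,d\xi\,d\alpha\ll1\qquad(j=1,2).
\end{equation}
Let $\chi_\varrho=\varrho^{-1}\chi_0(\cdot/\varrho)$. By \eqref{sobolev}, $\int\|P_\alpha-P_\alpha*\chi_\varrho\|_2^2\,d\alpha\ll\varrho^{s/2}$. On the other hand, Theorem \ref{horo} at the point $x\mathsf r_\alpha$, together with $\int\chi=\BR(f)$, gives
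\[
|P_\alpha*\chi_\varrho|\ll\varrho^{-\ell-1}2^{-\kappa_0k}+\varrho^{-2}2^{-k}\quad\text{on }[-1,1].
\]
Take $\varrho$ to be a small power of $2^{-k}$.
\end{proof}

\begin{prop}\label{bad}
Let $c=\kappa_1/12$. For every compact $\Omega'\subset G$ and every test pair, the set
\[
\{gw_0:g\in\Omega',\ |E_k(\Gamma g,\psi_0)|\ge2^{-ck}\}
\]
is covered by $O(2^{(9-c)k})$ balls of radius $2^{-3k}$.
\end{prop}
\begin{proof}
Fix $R$ large. By Lemma \ref{rich}, we may discard the circles $z$ with $\#\Gamma_R(z,k)\ge2^{(s+c)k}$. Let $g$ be one of the remaining frames, and let $x=\Gamma g$.

For $h\in H$ near $e$ and bounded $w$, we have $hu_w=u_{\phi(w)}p$. Here $\phi$ is a real M\"obius map which sends $\Lambda_{xh}$ to $\Lambda_x$, the matrix $p$ is upper triangular, and both are within $O(d(h,e))$ of the identity. So is $a^{-k}pa^k$, and $\im\phi(w)=|\phi'(w)|\im w$. Changing variables in both terms of $E_k$ and using the trivial bound, we find
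\[
|E_k(xh,\psi_0)-E_k(x,\psi_0)|\ll d(h,e)\,2^{-sk}\#\Gamma_R(gw_0,k)\le d(h,e)\,2^{ck}.
\]
In arbitrary directions, each term of $E_k$ is Lipschitz with constant $O(2^{2k})$. Hence, for large $k$, we have $|E_k|\ge2^{-ck-1}$ on $gB_H(2^{-3ck})B_G(2^{-3k})$, a set of volume $\gg2^{-9ck-9k}$. These sets are disjoint when the circles $gw_0$ are separated by a large multiple of $2^{-3k}$. By Lemma \ref{L2}, a family separated in this way has $O(2^{(9+11c-\kappa_1)k})$ members.
\end{proof}

\section{Polynomial equidistribution}\label{proofs}
In this section we apply Proposition \ref{full} twice, first to identify $s^*$ and then to obtain the power saving.

\begin{lem}\label{sstar}
We have $s^*=s$.
\end{lem}
\begin{proof}
Suppose that $s^*=s+2c$ with $c>0$. Choose circles $z_i$ with $\delta(z_i)=0$ and $\dim_H(C_{z_i}\cap\Lambda)\to s^*$. On each of them take a frame with $g^\pm\in\Lambda$, flow it backwards, move it by $u_{-1/2}$, and translate it by $\Gamma$. This gives frames $g_i$ in a fixed compact set with $\delta(g_iw_0)=0$ and $\dim_H(\Lambda_{\Gamma g_i}\cap[0,1])\to s^*$. Take $\theta=s/2$, and $\tau$ as in Lemma \ref{close}. By part (2) of that lemma, we can choose $T_i$ so large that $(g_i,T_i)$ is admissible, $g_iw_0$ is $(\theta,\tau,T_i)$-spread, and $\log\#\cB_\Omega(g_i,T_i)\ge s^*T_i-o(T_i)$ for a suitable $\Omega$.

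Let $b\le\min(b_0,1/2)$, where $b_0$ is given by Proposition \ref{full} with $\e_0=c/2$, and put $k=bT$. By Proposition \ref{iso}(1), at most $2^{s^*(T-k)+(s+c)k+o(T)}$ branches satisfy $\#\Gamma_R(Z_{T-k},k)<2^{(s+c)k}$. This is a vanishing proportion. For the other branches, Lemma \ref{rich} covers the circles $Z_{T-k}$ by $O(2^{(3-c)k})$ balls of radius $2^{-k}$. This contradicts Proposition \ref{full}.
\end{proof}

\begin{prop}\label{saving}
Let $0<\theta<s$ and $0<\tau\le1/100$, and let $\Omega$ be compact. There are $\kappa>0$ and a finite set $\cE_0\subset\cE$ such that the following holds for all large $T$. Let $g\in\Omega$, and suppose that $gw_0$ is $(\theta,\tau,T)$-spread and at distance at least $2^{-\kappa T}$ from $\cE_0$. Then
\[
|E_T(\Gamma g,\psi)|\le2^{-\kappa T}
\]
for every test pair and every $\psi$ supported in $[1/4,3/4]$ with $\|\psi\|_{C^1}\le1$.
\end{prop}
\begin{proof}
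Suppose not. Enumerate $\cE$, and negate the statement with $\kappa=1/i$ and $\cE_0$ the first $i$ circles. We get an admissible sequence $(g,T)$ with $gw_0$ spread, together with test pairs and functions $\psi$, such that $|E_T(x,\psi)|\ge2^{-o(T)}$ for $x=\Gamma g$.

Let $c$ be as in Proposition \ref{bad}, and let $b_0$ be given by Proposition \ref{full} with $\e_0=c/6$. Put $b=\min(b_0,s)$, $k=bT/3$, $n=T-k$ and $x_j=xu_{j2^{-n}}a^n$. The function $\psi$ differs from $\sum_j\psi(j2^{-n})\psi_0(2^n\cdot-j)$ by $O(2^{-n})$. By \eqref{scaling} and the trivial bound,
\[
E_T(x,\psi)=2^{-sn}\sum_j\psi(j2^{-n})E_k(x_j,\psi_0)+O(2^{k-sT}).
\]
Also by the trivial bound, $|E_k(x_j,\psi_0)|$ is at most $O(2^{-sk})$ times the number of branches $r\in\cB_{\Omega_1}(g,T)$ with $|r-j2^{-n}|\le2^{1-n}$.

By Proposition \ref{iso}(1) and Lemma \ref{sstar}, at most $2^{sn+o(T)}$ terms of the sum are nonzero. So the terms with $|E_k(x_j,\psi_0)|<2^{-ck}$ contribute at most $2^{-ck+o(T)}$. The remaining terms must contribute at least $2^{-o(T)}$. Hence the set $W$ of branches attached to them satisfies $\log\#W\ge sT-o(T)$. For $r\in W$, the circle $Z_n(r)$ equals $g'w_0$ for a bounded representative $g'$ of such an $x_j$. By Proposition \ref{bad}, $Z_n(W)$ is covered by $O(2^{(3-c/3)bT})$ balls of radius $2^{-bT}$. This contradicts Proposition \ref{full}.
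\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $t$ is large. By a partition of unity and translation along $U$, which does not change $z$, we may assume that $\psi$ is supported in $[1/4,3/4]$. Write $t=T\ln2+t'$ with $0\le t'<\ln2$. If (2) fails, then $z$ is $(\theta,\tau,T)$-spread by Lemma \ref{close}. If (3) also fails, with $\kappa$ half the constant of Proposition \ref{saving}, then that proposition applies. After enlarging $\Omega$, use it with suitable multiples of the pairs
\[
\bigl(e^{(2-\delta)t'}f(\cdot\,a_{t'}),\ \BR(f)e^{t'}\chi_0(e^{t'}\cdot)\bigr)\qquad\text{and}\qquad\bigl(0,\ e^{t'}\chi_1(e^{t'}\cdot)\bigr),
\]
where $\chi_1(v)=(v\chi_0(v))'$. The first pair has matching integrals by Theorem \ref{horo}, and $\int\chi_1=0$. They give the two estimates in (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Choose $\delta_{\max}<\theta<s$. There are no exceptional circles, and by Lemma \ref{close} every circle in $\Omega w_0$ is spread for all large $T$. So the preceding proof gives conclusion (1) of Theorem \ref{main2} for all $t$. Integrating the bound on $\partial_t\sigma_{x,t}$ shows that $\sigma_x$ exists and that $|\sigma_x(\psi)-\sigma_{x,t}(\psi)|\ll e^{-\kappa t}\|\psi\|_{C^1}$.
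\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
From the definition,
\begin{equation}\label{sigmascale}
\sigma_{xa_t}(\psi(e^{-t}\cdot))=e^{st}\sigma_x(\psi).
\end{equation}
If $g^-\in\Lambda$, the points $xa_{-t}$, $t\ge0$, stay in a compact set. Applying \eqref{asym} at $xa_{-t}$ with $e^t=L$ gives (1).

The function $x\mapsto\sigma_{x,t}(\psi)$ is locally Lipschitz with constant $O(e^{2t})$, and is within $O(e^{-\kappa t})$ of $\sigma_x(\psi)$. So $x\mapsto\sigma_x(\psi)$ is locally H\"older. The function $v\mapsto\sigma_{xu_{iv},t}(\psi)$ is a mollification of the projection of $\psi\mu_x$ to the imaginary axis. Hence $v\mapsto\sigma_{xu_{iv}}(\psi)$ is the density of that projection. Every rotated copy of $\Lambda$ is of the form $\Lambda_x$, so (2) follows.

For (3), take $f\ge0$ equal to $1$ on a large compact set, and $\psi\ge0$ equal to $1$ on $[-1,2]$. Then \eqref{asym} gives
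\begin{equation}\label{cover}
N_{e^{-t}}(\Lambda_x\cap[0,1])\ll e^{st}\bigl(\sigma_x(\psi)+e^{-\kappa t}\bigr).
\end{equation}
Thus $\mathcal H^s(C_z\cap\Lambda)$ is finite, and it vanishes unless $\sigma_x\ne0$ for some frame $x$ on the plane of $z$. Conversely, $\sigma_x$ is carried by $\Lambda_x\cap\R$, and by \eqref{sigmascale} it locally gives mass $O(\varrho^s)$ to intervals of length $\varrho$. So $\sigma_x\ne0$ implies $\mathcal H^s(C_z\cap\Lambda)>0$. If $\sigma_x\ne0$, then $\overline{xH}$ contains the support of $\BR$ by \eqref{asym}, and so $\Gamma z$ is dense in $\cC_\Lambda$. Finally, the set $\{x:\sigma_x\ne0\}$ is open and nonempty by the proof of (2), and its circles lie in $\cC_\Lambda$. So it meets the $H$-orbit of any circle whose $\Gamma$-orbit is dense in $\cC_\Lambda$.
\end{proof}

\section{Subgroups of arithmetic lattices}\label{arith}
In this section $\Gamma$ is as in Corollary \ref{cor2}, so $s>1/2$.

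Suppose that some circle has a non-elementary stabilizer. Then, after an algebraic change of coordinates and a scaling, $Q$ is defined over a totally real field $k$, it is definite at the other real places, and a finite index subgroup of $\Gamma$ lies in $\operatorname{SO}(Q,\mathcal O_k)$ \cite[\S\S9.5, 10.2]{MR}. A circle $z'$ with $\delta(z')>0$ is then proportional to an integral vector $y$. The translates of $y$ by this subgroup are integral and have the same value of $Q$, so their other Galois conjugates are bounded in terms of those of $Q(y)$. It follows that $\Gamma z'$ is closed, and that for some constant $C$,
\begin{equation}\label{heights}
\hgt(\gamma z')\ll\hgt(z')^C\qquad\text{whenever }\|z'\|,\|\gamma z'\|\le R.
\end{equation}
Since $\delta_{\max}\le1<2s$, condition (P) holds.

The remaining issue is the positivity of the main term. For this we construct an open set of frames which returns to itself along many branches, in the manner of Moreira and Yoccoz \cite{MY}.

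\begin{lem}\label{open}
For every $s'<s$ there is a nonempty open set of $z\in\cC$ with $\dim_H(C_z\cap\Lambda)\ge s'$.
\end{lem}
\begin{proof}
Fix a smooth nonzero $\psi\ge0$ supported in $[1/4,3/4]$, and put $\phi_n(g)=\sigma_{\Gamma g,n\ln2}(\psi)$. By \eqref{sobolev}, almost every projection of a bounded piece of $\mu_x$ is absolutely continuous. The lift of $\BR$ to $G$ is invariant under $N$ and the $\mathsf r_\alpha$. So by Fubini's theorem there is a bounded open set $\Omega\subset G$ in which $\lim\phi_n>0$ on a set of positive $\BR$-measure. Fix $R$ large in terms of $\Omega$.

Fix $0<A<\min(1/200,s-1/2)$ and a small $\eta>0$. Let $\mathcal S_m$ be the set of $z'$ with $\|z'\|\le R$ and $\delta(z')>0$ whose orbit contains a point of norm at most $R$ and height at most $2^{2\eta m}$. By \eqref{heights}, $\#\mathcal S_m\ll2^{C'\eta m}$ for some $C'$. We take $\eta$ with $C'\eta<A(s-1/2)/4$. Call $z$ \emph{$m$-good} if its distance to $\mathcal S_m$ exceeds $2^{-Am}$. For large $m$, this excludes alternative (2) of Theorem \ref{main2} when $|t-m\ln2|\le1$.

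Let $\kappa$ and $\cE_0$ be given by that theorem, and fix $0<\e<\kappa/(6\ell)$ and $0<\e'<\e A(s-1/2)/8$. By Proposition \ref{iso}(1) and a diagonal argument, we may enlarge $\cE_0$ so that $\#\Gamma_R(z,j)\ll_c2^{(s+\e')j}$ whenever $z$ is at distance at least $c$ from $\cE_0$. The frames in $\Omega$ whose circle lies in a given ball of radius $\varrho$ have $\BR$-measure $O(\varrho)$, by $N$-invariance. So Egorov's theorem gives $c>0$ and a compact set $\mathcal G\subset\Omega$ of positive $\BR$-measure, on which $\ph i_n\ge3c$ for all large $n$, and whose circles are at distance at least $2c$ from $\cE_0$. For $n$ large, put
\[
\mathcal L=\{g\in\Omega:gw_0\text{ is $n$-good},\ d(gw_0,\cE_0)>c,\ \phi_n(g)>c\}.
\]
This set is open. It meets $\mathcal G$, because the frames in $\Omega$ which are not $n$-good have measure $O(2^{(C'\eta-A)n})$.

\smallskip\noindent{\bf Claim.} For $g\in\mathcal L$ and $\e n\le m\le n$, the number of branches of length $n$ for which $Z_n$ is not $m$-good is $O(2^{(s-\e')n})$.

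Suppose that $\|Z_n-z'\|\le2^{-Am}$ with $z'\in\mathcal S_m$. Put $z'_j=\gamma_j^{-1}\gamma_nz'$ and $d_j=\|Z_j-z'_j\|$. Let $j$ be the least index with $d_j,\dots,d_n\le2^{-Am/2}$. Then $z'_j\in\mathcal S_m$. Given $z'_j$ and the first $j$ digits of the branch, Lemma \ref{linalg} leaves $O(1+(2^{n-j}d_n/d_j)^{1/2})$ continuations. If $j>0$, then $d_n\ll d_j$ and $n-j\ge Am/2-O(1)$. If $j=0$, then $d_0\ge2^{-An}$, since $gw_0$ is $n$-good. So the number of branches in question is
\[
\ll2^{C'\eta m}\Bigl(\sum_{j\le n-Am/2+O(1)}2^{(s+\e')j+(n-j)/2}+2^{(1+A)n/2}\Bigr)\ll2^{(s+\e')n-A(s-1/2)m/4},
\]
which proves the claim.

\smallskip
Let $0\le f\le1$ equal $1$ on $\Gamma\mathcal G$ and be supported in its $2^{-3\e n}$-neighborhood, with $\|f\|_{C^\ell}\ll2^{3\ell\e n}$. Since $\phi_{\e n}$ is $O(2^{2\e n})$-Lipschitz, $\phi_{\e n}\ge2c$ on the support of $f$. For $g\in\mathcal L$, Theorem \ref{main2} gives $\int\psi(r)f(\Gamma gu_ra^n)\,dr\gg2^{(s-1)n}$. So there are $\gg2^{sn}$ points $r\in[1/4,3/4]$, separated by $2^{1-n}$, for which $\Gamma gu_ra^n$ has a representative $g'$ within $2^{-3\e n}$ of $\mathcal G$. By the claim, for most of them $g'w_0$ is $m$-good for all $\e n\le m\le n$. The bound on $\partial_t\sigma_{x,t}$ then gives $\phi_n(g')\ge2c-o(1)$, so $g'\in\mathcal L$.

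We can now iterate. For each $g\in\mathcal L$ we obtain a Cantor set in $\Lambda_{\Gamma g}\cap[0,1]$ with contraction ratio $2^{-n}$ and $\gg2^{sn}$ separated children at each step. Its dimension is at least $s-O(1/n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $z$ be Diophantine with exponent $D$. For $\eta=1/(400D)$, alternatives (2) and (3) of Theorem \ref{main2} fail for all large $t$. Integrating the bound on $\partial_t\sigma_{x,t}$ gives the existence of $\sigma_x$ and \eqref{asym}. If $\sigma_x\ne0$, then $\Gamma z$ is dense in $\cC_\Lambda$, as in the proof of Corollary \ref{cor1}.

Suppose that $\sigma_x=0$. Apart from one point, $C_z\cap\Lambda$ is a countable union of M\"obius images of sets $\Lambda_{x'}\cap[0,1]$, where $x'\in xUa^{\mathbb N}$ lies in a fixed compact set. The circles of these points are Diophantine with the same exponent, and $\sigma_{x'}=0$. By \eqref{cover}, $\dim_H(C_z\cap\Lambda)\le s-\kappa$. By Lemma \ref{open}, $\Gamma z$ is then not dense in $\cC_\Lambda$.
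\end{proof}

\section{Appendix: Generic groups}
Here we check that Theorem \ref{main1} applies to typical groups.

\begin{prop}\label{generic}
Condition {\rm(B)} holds for Lebesgue almost every Schottky group of rank at least $2$, and for almost every quasi-Fuchsian closed surface group.
\end{prop}
\begin{proof}
Work on the universal cover $\mathcal T$ of the deformation space, a connected complex manifold with a base point. Let $L_\gamma$ be a holomorphic branch of the complex length of $\gamma\ne e$. Let $l_\gamma$ be its real part at the base point, where we take $|\im L_\gamma|\le\pi$. The functions $L_\gamma/l_\gamma$ have positive real part and are bounded at the base point, so they form a normal family.

There is a finite subset of $\mathcal T$ on which each function $\operatorname{Re}L_\gamma/l_\gamma$ takes a value at least $2$. For Schottky groups, take a group with very small defining discs. For surface groups, pinch in turn each curve of a filling system and use the collar lemma. So no limit of the family is constant.

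By compactness, on a given compact subset of $\mathcal T$, some derivative of $\im L_\gamma/l_\gamma$ of bounded positive order is bounded away from zero at each point. The standard sublevel set estimate gives $\alpha>0$ such that, in this compact set, the points with $\operatorname{dist}(\im L_\gamma,2\pi\mathbb Z)\le\e$ have measure $O(l_\gamma\e^\alpha)$. There are $O(e^{2L})$ conjugacy classes with $l_\gamma\le L$. For $D$ large, the Borel-Cantelli lemma shows that at almost every point $\operatorname{dist}(\im L_\gamma,2\pi\mathbb Z)\gg e^{-Dl_\gamma}$ for all $\gamma\ne e$. Since $\operatorname{tr}\gamma=\pm2\cosh(L_\gamma/2)$ and $l_\gamma\ll\ln\|\gamma\|$, this gives (B).
\end{proof}

\end{document}
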